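\documentclass[aps,pre,amsmath,amsfonts,amssymb,nofootinbib,notitlepage,a4paper]{revtex4}
\usepackage{amsthm}
\newtheorem{myth}{Theorem}
\newtheorem{mycor}{Corollary}
\newtheorem{myprop}{Proposition}
\newtheorem{mylemma}{Lemma}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\cR{\mathcal{R}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\dd{\mathrm{d}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{The phase diagram of the Anderson model on tree graphs of large connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model on the regular tree of large branching number $K$, for a random potential with bounded density $\rho$. With no further assumption, we prove that at almost every energy $E$ with $\rho(E)>0$ the spectrum turns from localized to purely absolutely continuous at a hopping $t$ asymptotic to $1/(4\rho(E)K\log K)$. Where $\rho$ is Lipschitz and positive, we show that there is exactly one critical hopping. We give a closed equation that determines it to all orders in $1/\log K$, with a relative error $O(1/(K\log K))$. The same equation locates the transition at the zeros of $\rho$ and in the Lifshitz tails, and the transition is again unique there if $\rho$ is smooth. For the uniform distribution on $[-1,1]$ we follow the transition from the first extended states, at $tK\log K\simeq 1/2$, to the last localized ones, at $tK\log K\simeq 4$.
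\end{abstract}

\maketitle

\section{Introduction}

Whether a quantum particle in a random potential travels or stays trapped is a question that goes back to Anderson \cite{And}. On regular trees both behaviors are known to occur, and one may hope to locate the transition exactly. Let $\mathcal T_K$ be the rooted tree in which every vertex has $K$ children, and let $A_K$ be its adjacency matrix. We consider on $\ell^2(\mathcal T_K)$ the operator
\begin{equation}
H=-tA_K+V ,
\end{equation}
where $t>0$ and the $V_x$ are independent with a common density $\rho$. Its spectrum is almost surely the closure of
\[
\cS_t=\{E:\ \mathrm{dist}(E,\mathrm{supp}\,\rho)<2t\sqrt K\}.
\]

To describe the two phases, let $Q(x,y;I)$ be the total variation on $I$ of the spectral measure of $H$ associated with $\delta_x$ and $\delta_y$. We call $(t,E)$ \emph{localized} if there are an open interval $I\ni E$ and $C,\mu>0$ such that, for all $x$ and $n$,
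\[
\sum_{y:\,\mathrm{dist}(x,y)=n}\E\, Q(x,y;I)\le Ce^{-\mu n}.
\]
This implies pure point spectrum and exponential dynamical localization in $I$ \cite[Ch.~7]{AWbook}. Energies outside the spectrum count as localized. We call $(t,E)$ \emph{extended} if some open interval around $E$ lies in the spectrum and almost surely carries only absolutely continuous spectrum.

Abou-Chacra, Anderson and Thouless \cite{ACAT,ACT} proposed a criterion for the transition on the tree, in terms of the largest eigenvalue of an integral kernel. Localization at strong disorder was proved in \cite{AM,Ai}, and extended states at weak disorder in \cite{Kl}. Aizenman and Warzel \cite{AW} found two nearly complementary criteria for the two phases; the one for extended states requires $\rho$ to be bounded below on every compact set. For bounded potentials and weak disorder they showed that the edges of the spectrum are extended \cite{AW11}.

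The limit $K\to\infty$ was made rigorous by Bapst \cite{Bapst}. Take $t=g/(K\log K)$ and $\rho$ Lipschitz, with power-law decay and a condition on its support. If $\rho(E)>0$ and $K$ is large, he obtained localization near $E$ when $4g\rho(E)<1$, and some continuous spectrum when $4g\rho(E)>1$. The strongest result so far is that of Aggarwal and Lopatto \cite{AL}, transferred to random regular graphs in \cite{LL}. It applies to densities that are differentiable, positive everywhere, $O(v^{-2})$ at infinity, and have finitely many critical points. It gives a sharp mobility edge within $o(1)$ of each energy where $4g\rho(E)=1$ and $\rho'(E)\neq0$. These works leave out the uniform distribution, the zeros of $\rho$, the uniqueness of the critical hopping, and the corrections to the leading order. The corrections decay only like $\log\log K/\log K$, and have been studied non-rigorously in \cite{ACAT,Bapst,Par,TCT}.
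\\

We now state our results. Assumption \textbf{(A)} below is in force throughout. The others are used only where stated, and $J$ denotes a compact interval.
\begin{description}
\item[(A)] $\rho$ is bounded.
\item[(B)] $\rho$ is H\"older continuous, with exponent $\alpha\in(0,1]$, in a neighborhood of $J$.
\item[(C)] $\rho$ is Lipschitz and positive in a neighborhood of $J$.
\item[(D)] $\rho$ is smooth and all its derivatives are integrable.
\end{description}
Call $E$ \emph{regular} if $\rho$ is continuous at $E$, or if $E$ is a Lebesgue point of $\rho$ at which $\int_{|x|>u}\rho(E+x)\,\dd x/x$ stays bounded as $u\to0$. Almost every energy is regular, since the Hilbert transform of an integrable function exists almost everywhere.

\begin{myth}\label{th1}
Let $E$ be regular and $g>0$. For $K$ large enough:
\begin{itemize}
\item if $4g\rho(E)<1$, then $(t,E)$ is localized for all $t\le g/(K\log K)$;
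\item if $4g\rho(E)>1$, then $(t,E)$ is extended for all $t\ge g/(K\log K)$.
\end{itemize}
If $\rho$ is continuous at $E$, the same holds on a neighborhood of $E$ that does not depend on $K$.
\end{myth}

\begin{mycor}\label{cor}
The largest hopping $t_c(K)$ below which all energies are localized satisfies $4\|\rho\|_\infty\, t_c(K)\,K\log K\to1$.
\end{mycor}

To go beyond the leading order, set $M_0=\rho(E)$ and
\begin{equation}\label{defM}
M_1=\int_{|x|>t}\frac{\rho(E+x)}{|x|}\,\dd x,\qquad
M_2=\iint_{|x|,|y|>t}\frac{\rho(E+x+y)}{|x||y|}\,\dd x\,\dd y,\qquad
\Lambda(t,E)=M_1+\sqrt{M_0M_2}.
\end{equation}

\begin{myth}\label{th2}
Assume \textbf{(B)}. For $K$ large enough and all $E\in J$, the equation
\begin{equation}\label{closed}
Kt\,\Lambda(t,E)=1
\end{equation}
has a unique solution $t_*(K,E)$ in $(0,K^{-1/2})$. The point $(t,E)$ is localized if $t<(1-K^{-\alpha/3})t_*$. It is extended if $t>(1+K^{-\alpha/3})t_*$ and $E\in\cS_t$.
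\end{myth}

Here $\rho$ may vanish. Where it does, $Kt_*\to1/\E|V-E|^{-1}$. This covers the Lifshitz tails $\cS_t\setminus\mathrm{supp}\,\rho$, and answers the two questions about zeros of $\rho$ raised in the conclusion of \cite{Bapst}. With more regularity, no window is left between the two phases.

\begin{myth}\label{th3}
Assume \textbf{(C)} or \textbf{(D)}. For $K$ large enough there is a continuous function $t_c(K,\cdot)$ on $J$ such that $(t,E)$ is localized if $t<t_c(K,E)$, and extended if $t>t_c(K,E)$ and $E\in\cS_t$. Under \textbf{(C)}, uniformly on $J$,
\begin{equation}\label{tc}
t_c(K,E)=t_*(K,E)\left(1+O\Big(\frac1{K\log K}\Big)\right).
\end{equation}
Under \textbf{(C)}, if moreover $\rho'$ or $-\rho'$ is bounded below by a positive constant near $J$, then $t_c(K,\cdot)$ is strictly monotone.
\end{myth}

The last statement gives the sharp mobility edges of \cite{AL} under purely local assumptions. Theorem~\ref{th3} also applies where $\rho'$ vanishes, for instance at the band center of the Gaussian, Cauchy and uniform distributions. For the uniform distribution we can also treat the jumps of $\rho$.

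\begin{myth}\label{th4}
Let $\rho=\frac12\mathbf 1_{[-1,1]}$, fix $g,\epsilon>0$, and let $K$ be large enough. If $g<1/2$, all energies are localized for $t\le g/(K\log K)$. If $g>4$, the whole spectrum is purely absolutely continuous for all $t\geq g/(K\log K)$. If $1/2<g\le4$ and $t=g/(K\log K)$, then $(t,E)$ is extended for $|E|\le E_-$ and localized for $|E|\ge E_+$, where
\[
E_\mp=\begin{cases}
1-K^{-a(g)\pm\epsilon},\quad a(g)=\frac2g\big(1-\sqrt{2-2g}\,\big),&\text{if }1/2<g<2\sqrt2-2,\\[1mm]
1\mp K^{-1+\epsilon}&\text{if }2\sqrt2-2\le g\le2,\\[1mm]
1+K^{-2/g\mp\epsilon}&\text{if }2<g\le4.
\end{cases}
\]
\end{myth}

The regime $g>2$ agrees with the heuristic analysis of the band edge in \cite{TCT}. Inside the band, the formula of \cite{TCT} amounts to replacing $\Lambda$ by $2M_1$, which gives the exponent $2-1/g$ in place of $a(g)$.
\\

The paper is organized as follows. Section~\ref{sec_crit} reduces both phases to the spectral radius of a transfer operator. In Sec.~\ref{sec_asym} we bound this radius by $2\times2$ matrices and prove Theorems~\ref{th1}, \ref{th2} and~\ref{th4}. Theorem~\ref{th3} is proved in Sec.~\ref{sec_unique}. Section~\ref{sec_num} makes (\ref{closed}) explicit and compares it with numerical data, and Sec.~\ref{sec_ccl} lists what remains open. Three estimates on the real recursion are proved in the appendix.

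\section{The transfer operator and the criteria for the two phases}\label{sec_crit}

\subsection{Strategy of the proof}

Let $\Gamma_x(z)$ be the diagonal Green function at $x$ of the restriction of $H$ to $x$ and its descendants, and let $y_x=t^2\Gamma_x$. The Schur complement formula gives
\begin{equation}\label{rec}
y_x=\frac{t^2}{V_x-z-\sum_{c\ \text{child of}\ x}y_c}.
\end{equation}
Given a probability law $\nu$ on $\R$, let $y_1,\dots,y_K$ be independent with law $\nu$. Denote by $\widetilde w_\nu$ the density of $D=V-E-\sum_{i\le K}y_i$, and by $w_\nu$ that of $W=V-E-\sum_{i\le K-1}y_i$. Both are bounded by $\|\rho\|_\infty$. Both depend continuously in $L^1$ on $(E,\nu)$, laws being given the weak topology.

Let $\cR\nu=\cR_{t,E}\nu$ be the law of $t^2/D$. Its density is $t^2y^{-2}\widetilde w_\nu(t^2/y)$, so
\begin{equation}\label{tail}
\cR\nu(|y|>u)\le 2\|\rho\|_\infty t^2/u .
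\end{equation}
Let $\cA_{t,E}$ be the set of laws that lie in the range of every iterate of $\cR$. The map $\cR$ is continuous, and the laws obeying the bound (\ref{tail}) form a compact set. Hence $\cA_{t,E}$ is compact and nonempty, and $\cR\cA_{t,E}=\cA_{t,E}$. It contains the fixed points of $\cR$. It also contains all limit points of $\cR^{n_k}_{t_k,E_k}\nu_k$ when $n_k\to\infty$ and $(t_k,E_k)\to(t,E)$.

For a bounded integrable $w\ge0$, define on $L^2(\R)$
\begin{equation}
Uf(x)=\frac t{|x|}f\Big(\frac{t^2}x\Big),\qquad C_wf(y)=\int w(y+x)f(x)\,\dd x,\qquad T=C_wU .
\end{equation}
The operator $U$ is self-adjoint and unitary, and $C_w$ is self-adjoint with norm at most $\|w\|_1$. Let $r_t(w)$ be the spectral radius of $T$. Let $r^+(t,E)$ and $r^-(t,E)$ be the supremum and the infimum of $r_t(w_\nu)$ over $\nu\in\cA_{t,E}$. Up to a reflection, $T$ is the adjoint of the kernel of \cite{ACAT,Bapst} at its symmetric point.

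\begin{myprop}\label{prop1}
Let $K\ge3$.
\begin{enumerate}
\item If $Kr^+(t,E)<1$, then $(t,E)$ is localized.
\item If $E\in\cS_t$ and $Kr_t(w_\nu)>1$ for every fixed point $\nu$ of $\cR_{t,E}$, then $(t,E)$ is extended. This applies in particular if $Kr^-(t,E)>1$.
\end{enumerate}
\end{myprop}

\begin{myprop}\label{prop2}
There are absolute constants $c_0>0$ and $K_0$ such that, if $K\ge K_0$, $E\in\cS_t$ and $\P(|V-E|\le c_0Kt)\ge1/2$, then $(t,E)$ is extended.
\end{myprop}

Proposition~\ref{prop1} is the criterion of \cite{ACAT}, in a form close to \cite{AW,Bapst,AL}. We prove it in full because we need it under \textbf{(A)} alone. Its first part uses the operator method of Kunz and Souillard \cite{KS} with the finite volumes of \cite{Bapst}. Its second part rests on the resonance mechanism of \cite{AW}. After these two propositions, what remains is to estimate $r^\pm$ for $t=O(1/K)$.

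\subsection{The spectral radius}

Let $\phi(y)=(t^2+y^2)^{-1/2}$, so that $U\phi=\phi$.

\begin{mylemma}\label{lem_r}
The function $r_t(w)$ is continuous in $t$ and in $w$ for the $L^1$ norm, and $r_t(w)=\lim_n\langle\phi,T^n\phi\rangle^{1/n}$. If $r_t(w)>0$, it is an eigenvalue of $T$ with a nonnegative eigenfunction.
\end{mylemma}

\begin{proof}
Suppose first that $w$ is supported in $[-R,R]$. The kernel of $C_wUC_w$ is $t\int w(y+x)w(y'+t^2/x)\,\dd x/|x|$, which is locally bounded. For $|y|>2R+2t$ it is $O(1/|y|)$, and it vanishes unless $|y'|\le R+t$. By symmetry it is at most $C\phi(y)\phi(y')$. Hence $T^2$ is compact, and
\[
\|T^{n+4}\|\le C\langle\phi,T^n\phi\rangle .
\]
By approximation $T^2$ is compact for every $w$, so the spectrum of $T$ is countable. The spectral radius is norm continuous at such an operator \cite{New}. Continuity in $t$ follows from $r_t(w)=r_1(tw(t\,\cdot))$.

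Applying the displayed bound to $w\mathbf 1_{[-R,R]}\le w$ and letting $R\to\infty$ gives $r_t(w)\le\liminf\langle\phi,T^n\phi\rangle^{1/n}$. The opposite bound is clear. Finally, if $r=r_t(w)>0$, the Krein--Rutman theorem \cite{KR} gives a nonzero $f_0\ge0$ with $T^2f_0=r^2f_0$. Then $rf_0+Tf_0$ is the required eigenfunction.
\end{proof}

When $w$ is a probability density, let $W_j$ be independent with density $w$, and set
\[
\gamma_j=\begin{pmatrix}W_j/t&-1\\1&0\end{pmatrix},\qquad \Pi_n=\gamma_n\cdots\gamma_1 .
\]
Since $\gamma_j(t,y)=\frac{W_j-y}{t}\big(t,\frac{t^2}{W_j-y}\big)$, we have $T^n\phi(y)=\E\|\Pi_n(t,y)\|^{-1}$. With $e_\theta=(\cos\theta,\sin\theta)$, this gives
\[
t\langle\phi,T^n\phi\rangle=\E\int_0^\pi\|\Pi_ne_\theta\|^{-1}\dd\theta .
\]
If $\Pi\in SL_2(\R)$ has norm $N$, then up to a shift of $\theta$ we have $\|\Pi e_\theta\|^2=N^{-2}\cos^2\theta+N^2\sin^2\theta$. Therefore
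\begin{equation}\label{sl2}
\frac\pi N\le\int_0^\pi\frac{\dd\theta}{\|\Pi e_\theta\|}\le\frac{C\log(eN)}N,\qquad
\big|\{\theta\in[0,\pi]:\|\Pi e_\theta\|\le2\}\big|\ge\frac1N .
\end{equation}
As $\|\Pi_n\|\le\prod_j(1+|W_j|/t)$, the first inequality and Lemma~\ref{lem_r} give
\begin{equation}\label{crude}
r_t(w)\ge\E\,(1+|W_1|/t)^{-1}.
\end{equation}

\subsection{Localization}

We prove the first part of Proposition~\ref{prop1}. Fix $r^+<\lambda<1/K$. For each $\nu\in\cA_{t,E}$, some power of $T$ satisfies $\|T^n\|<\lambda^n$, and this persists under small $L^1$ changes of $w_\nu$. Let $T^{(R)}_{E'}$ be the operator built from $R$ iterations of $\cR_{t,E'}$, started from the point mass at $0$. By compactness there are $C$, $R_0$ and a bounded open interval $I\ni E$ such that
\[
\|(T^{(R)}_{E'})^n\|\le C\lambda^n\qquad\text{for all }n\ge0,\ R\ge R_0,\ E'\in I .
\]

Let $x_0,\dots,x_n$ be a path, and restrict $H$ to the sites within distance $R$ of it. Let $Q_R$ be the corresponding correlator of $x_0$ and $x_n$ on $I$. In this subsection, $\Gamma_j$ is the Green function at $x_j$ once $x_{j-1}$ is removed. The Green function $G$ of the restriction satisfies
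\[
G(x_0,x_0;z)=\frac1{V_{x_0}-z-\Sigma(z)},\qquad G(x_0,x_n;z)=G(x_0,x_0;z)\prod_{j=1}^nt\Gamma_j(z),
\]
where $\Sigma$ and the $\Gamma_j$ are rational and do not depend on $V_{x_0}$. Taking residues, for almost every $V_{x_0}$ we find that $Q_R$ is the sum of $(1+\Sigma'(E'))^{-1}\prod_j|t\Gamma_j(E')|$ over the solutions $E'\in I$ of $E'+\Sigma(E')=V_{x_0}$. A change of variables gives
\[
\E\, Q_R=\int_I\E\Big[\rho(E'+\Sigma(E'))\prod_{j=1}^n|t\Gamma_j(E')|\Big]\dd E'
=\int_I\langle w_n,UT_{n-1}\cdots T_1w_0\rangle\,\dd E' .
\]
Here $w_j$ is the density of $V_{x_j}-E'$ minus the self-energies of the branches that leave the path at $x_j$, and $T_j=C_{w_j}U$. The second equality follows by integrating over the sites $x_0,x_1,\dots$ in turn.

We have $\|w_j\|_2^2\le\|\rho\|_\infty$ and $\|T_j\|\le1$. All the $T_j$ equal $T^{(R)}_{E'}$, except possibly at the site closest to the root. Hence $\E\, Q_R\le C\lambda^n$. As $R\to\infty$ the restrictions converge to $H$ in the strong resolvent sense, so $Q(x_0,x_n;I)\le\liminf Q_R$. Fatou's lemma and $K\lambda<1$ conclude the proof.

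\subsection{Extended states}

We prove the second part of Proposition~\ref{prop1}. By compactness and Lemma~\ref{lem_r}, its hypothesis holds on an open interval $I$ around $E$. For almost every energy in $I$, which we call $E$ again, the limits $y_x(E+i0)$ almost surely exist and are finite and nonzero. By (\ref{rec}), the probability $p$ that $y_x(E+i0)$ is real satisfies $p=p^K$. We suppose that $p=1$ and derive a contradiction. The law $\nu$ of $y_x(E+i0)$ is then a fixed point of $\cR$. Write $w=w_\nu$, so that $Kr_t(w)>1$.

\emph{Step 1: $w$ is continuous and positive.} Both $w$ and $\widetilde w_\nu$ are convolutions of a bounded function with an integrable one, hence continuous. The support of $\nu$ in $\R\cup\{\infty\}$ is mapped into itself by $y\mapsto t^2/(v-E-Ky)$ for each $v\in\mathrm{supp}\,\rho$. This map is elliptic when $|v-E|<2t\sqrt K$. Since $E\in\cS_t$, there are uncountably many such $v$, and one of them gives an irrational rotation. So $\nu$ has full support. (Similar arguments appear in \cite{Bapst,BCS}.) The density of $\nu$ is then positive on a dense open set, and that of $\nu*\nu$ is positive everywhere. As $K-1\ge2$, we get $w>0$.

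\emph{Step 2: resonances.} We claim that there is $n$ such that
\begin{equation}\label{reson}
K^n\,\P(\|\Pi_n\xi\|\le1/2)\ge3\qquad\text{for every real unit vector }\xi .
\end{equation}
The function $N^{-1}\log(eN)$ decreases on $[1,\infty)$. Treating $\|\Pi_n\|\le K^n$ and $\|\Pi_n\|>K^n$ separately in (\ref{sl2}) gives
\[
\langle\phi,T^n\phi\rangle\le Cn\,(\E\|\Pi_n\|^{-1}+K^{-n}).
\]
By Lemma~\ref{lem_r}, $K^n\E\|\Pi_n\|^{-1}\to\infty$.

If $\xi=(u_1,u_0)$ with $u_1\ne0$, the density of $\Pi_2\xi$ at $\xi'=(u_3,u_2)$ is
\[
p_2(\xi,\xi')=\frac{t^2}{|u_1u_2|}\,w\Big(t\,\frac{u_2+u_0}{u_1}\Big)\,w\Big(t\,\frac{u_3+u_1}{u_2}\Big).
\]
Set $p_2=0$ where $u_1u_2=0$. For any $\xi\neq0$, the vector $\Pi_4\xi$ has density $\E\,p_2(\gamma_1\xi,\gamma_4^{-1}\xi')$. This function is positive for $\xi,\xi'\ne0$, and lower semicontinuous by Fatou's lemma. So it is bounded below for $\|\xi\|=1$ and $1/8\le\|\xi'\|\le1/4$. The last bound in (\ref{sl2}) now gives $\P(\|\Pi_{n+4}\xi\|\le1/2)\ge c\,\E\|\Pi_n\|^{-1}$, with $c$ independent of $n$ and $\xi$. This proves (\ref{reson}).

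\emph{Step 3: the contradiction.} Take $z=E+i\eta$. Let $\xi_x=(t,y_x)/\|(t,y_x)\|$ and $S_x=j(\xi_x)>0$, where $j(\xi)=\Im(\overline{\xi_1}\xi_2)$. At the root,
\[
S_0=\frac{t\,|\Im D|}{t^2+|D|^2},
\]
where $D$ is the denominator in (\ref{rec}). As a function of $V_0$ this takes each value at most twice, so the law of $S_0$ has no atoms. Choose $\theta=\theta(\eta)$ with $\P(S_0>\theta)=\epsilon:=K^{-2n}$.

For $x$ at depth $n$, the vector $\xi_0$ is parallel to $\Pi^x_\eta\xi_x$. Here $\Pi^x_\eta$ is the product of the matrices $\gamma$ at the $n$ ancestors of $x$, in which $W$ is $V-z$ minus the $y$'s of the $K-1$ children off the path. Since $\Im W\le0$, we have $j(\gamma\xi)\ge j(\xi)$. Thus
\[
S_0\ge S_x/\|\Pi^x_\eta\xi_x\|^2 ,
\]
and each event $B_x=\{S_x>\theta,\ \|\Pi_\eta^x\xi_x\|\le1\}$ implies $S_0>\theta$.

As $\eta\to0$, the matrix $\Pi^x_\eta$ converges almost surely to a copy of $\Pi_n$ that is independent of the subtree at $x$. Moreover, the distance between $\xi_x$ and the real unit vector along $(t,\mathrm{Re}\,y_x)$ tends to $0$ almost surely. So (\ref{reson}) gives $\P(B_x)\ge3K^{-n}\epsilon-o(1)$. The $S_x$ at depth $n$ are independent, so $\P(B_x\cap B_{x'})\le\epsilon^2$ for $x\neq x'$. By inclusion--exclusion,
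\[
\epsilon\ge\P\Big(\bigcup_xB_x\Big)\ge3\epsilon-o(1)-K^{2n}\epsilon^2=2\epsilon-o(1),
\]
which is absurd for small $\eta$.

\emph{Step 4: purity.} We have shown that almost surely $\Im y_c(E+i0)>0$ for all $c$ and almost every $E\in I$. Write $G(x,x;z)=(V_x-z-\Sigma_x(z))^{-1}$, so that $\Im\Sigma_x\ge\Im y_c$ for any child $c$ of $x$. In $I$, the singular part of the spectral measure of $\delta_x$ is carried by $\{E\in I:\liminf_{\eta\to0}\Im\Sigma_x(E+i\eta)=0\}$. This set is Lebesgue null and does not depend on $V_x$. Integrating the spectral measure of $\delta_x$ over $V_x\in\R$ gives Lebesgue measure \cite{SW}. Hence the singular part almost surely vanishes, and the proof is complete.

\subsection{Large hopping}

We prove Proposition~\ref{prop2}. Rescale so that $t=1$, and let $h(x)=(1+|x|)^{-1}$. By (\ref{crude}), it suffices to show that no fixed point satisfies $\E h(W)\le1/K$. Suppose that one does, and let $p=\E h(D)$. Since $y_i$ is distributed as $1/D$, we have $\E h(y_i)=1-p$.

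Each $D+y_i$ is distributed as $W$, and $h(D+y_i)\ge h(D)h(y_i)$. Both $h(D)$ and $h(y_i)$ have variance at most $p(1-p)$. By the Cauchy--Schwarz inequality,
\[
\frac1K\ge\E\Big[h(D)\frac1K\sum_ih(y_i)\Big]\ge p(1-p)(1-K^{-1/2}).
\]
So $p\le4/K$ or $1-p\le4/K$.

In the first case $\E\min(|y_i|,1)\le8/K$. For $K$ large, with probability at least $e^{-9}$ all the $|y_i|$ are at most $1$. Given this event, their sum has mean at most $9$. Hence $\P(|W|\le c_0K+18)\ge e^{-9}/4$. With $c_0=e^{-9}/5$ and $K$ large, this contradicts $\E h(W)\le1/K$.

In the second case $\P(|y_i|\le1)=\P(|D|\ge1)\le8/K$. Resampling $y_1$ from a value above $1$ to a value below $-1$ changes $D$ by more than $2$. So $\P(y_1>1)\,\P(y_1<-1)\le16/K$, and one of these two probabilities is at least $1-C/K$. With probability bounded below, all the $y_i$ then have the same sign and modulus above $1$, while $|V-E|\le c_0K$. On this event $|D|\ge1$, which is again a contradiction for $K$ large.

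\section{Large $K$ asymptotics for the spectral radius}\label{sec_asym}

By Proposition~\ref{prop2}, if $C_0$ is a large constant and $t\ge C_0/K$, then all $E\in\cS_t$ in a given bounded set are extended. We therefore assume from now on that $t\le C_0/K$. Constants no longer depend on $K$, $t$ or $\nu$. We write
\[
L=\log(1/t),\qquad s=Kt^2L\le C_0tL,\qquad \ell_u(x)=|x|^{-1}\mathbf 1(|x|>u).
\]
With this notation $M_j=M_j(t,E)=(\ell_t^{*j}*\rho)(E)$. Splitting $\ell_t$ at $|x|=1$ shows that, for all $E$,
\begin{equation}\label{Mup}
M_1\le2\|\rho\|_\infty L+1,\qquad M_2\le4\|\rho\|_\infty L^2+CL .
\end{equation}

\subsection{Bounds by $2\times2$ matrices}

The next lemma takes the place of the test vectors of \cite{Bapst}. It needs no regularity of $w$.

\begin{mylemma}\label{lem_22}
Let $w\le\|\rho\|_\infty$ be a probability density, $t/L^2\le\tau\le t$, and $\ell=\ell_{t^2/\tau}$. For $j=0,1,2$, let $m_j^+$ and $m_j^-$ be the supremum and the infimum of $\ell^{*j}*w$ on $[-2\tau,2\tau]$. Set $\Lambda^\pm=m_1^\pm+(m_0^\pm m_2^\pm)^{1/2}$. Then, as $t\to0$,
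\[
t\Lambda^-\le r_t(w)\le t\,(\Lambda^++o(L)).
\]
If $\tau=t$, the term $o(L)$ can be omitted.
\end{mylemma}

\begin{proof}
Substituting $z=t^2/x$ in the region $|x|<\tau$ gives
\begin{equation}\label{split}
\frac{Tf(y)}t=\int\ell(x)w(y+x)f\Big(\frac{t^2}x\Big)\dd x+\int\ell(z)w\Big(y+\frac{t^2}z\Big)f(z)\,\dd z
+\int_{\tau\le|x|\le t^2/\tau}w(y+x)f\Big(\frac{t^2}x\Big)\frac{\dd x}{|x|}.
\end{equation}
For $f\ge0$, let $a^\pm(f)$ be the supremum and the infimum of $f$ on $[-\tau,\tau]$, and let $b(f)=\int\ell f$. In the first two integrals, $t^2/x$ and $t^2/z$ lie in $[-\tau,\tau]$. Dropping the third integral, we obtain
\begin{equation}\label{mat}
\begin{pmatrix}a^-(Tf)\\b(Tf)\end{pmatrix}\ge t\begin{pmatrix}m_1^-&m_0^-\\m_2^-&m_1^-\end{pmatrix}\begin{pmatrix}a^-(f)\\b(f)\end{pmatrix}.
\end{equation}
If $\tau=t$, the third integral vanishes, and the reverse inequality holds with $+$ in place of $-$. The two matrices have spectral radii $\Lambda^\pm$. Up to constants depending on $t$ and $\tau$, the quantity $\langle\phi,f\rangle$ is at least $a^-(f)+b(f)$. When $\tau=t$, it is also at most $a^+(f)+b(f)$. Iterating from $f=\phi$ and using Lemma~\ref{lem_r}, we get the lower bound, and the upper bound for $\tau=t$.

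In general, the third integral is at most $\|f\|_\infty$ times the convolution of $w$ with a function of mass $\kappa=4\log(t/\tau)=o(L)$. So, under $f\mapsto Tf$, the vector $(a^+(f),b(f)/L,\|f\|_\infty)$ is at most multiplied by
\begin{equation}\label{mat3}
tL\begin{pmatrix}m_1^+/L&m_0^+&C\kappa/L\\m_2^+/L^2&m_1^+/L&C\kappa/L\\C&C&C\kappa/L\end{pmatrix}.
\end{equation}
The entries of the matrix are bounded and its last column tends to $0$. Its spectral radius is therefore $\Lambda^+/L+o(1)$. As $\langle\phi,f\rangle$ is bounded by a multiple of $\|f\|_\infty+b(f)$, the lemma follows.
\end{proof}

\subsection{Removing the self-energy}

Let $\Sigma$ be a sum of at most $K$ variables whose laws satisfy the bound (\ref{tail}). Then
\begin{equation}\label{sig}
\E\min(|\Sigma|,1)\le Cs .
\end{equation}
For $\nu\in\cA_{t,E}$ we have $w_\nu(y)=\E\rho(E+y+\Sigma)$ with such a $\Sigma$. From now on the $m_j^\pm$ refer to $w=w_\nu$, and $\tau=t$ unless stated otherwise.

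\begin{mylemma}\label{lem_self}
For all $E$ and $t/L^2\le\tau\le t$, we have $m_1^\pm=M_1+O(\log L)$ and $m_2^\pm=M_2+O(L\log L)$. Under \textbf{(B)}, for $E\in J$ and $\tau=t$, we have $m_j^\pm=M_j+O(L^j(t+s)^\alpha)$ for $j=0,1,2$.
\end{mylemma}

\begin{proof}
Let $k$ be $\ell_u$ or $\mathrm{sgn}\cdot\ell_u$, with $u\le1/2$. We have $\|k(\cdot+x)-k\|_1\le C\log(2+|x|/u)$ and $\|k*\rho\|_\infty\le C\log(1/u)$. Hence
\begin{equation}\label{shift}
|k*\rho(E+x)-k*\rho(E)|\le C\log\big(2+\min(|x|,1)/u\big).
\end{equation}
The same bound holds for $\ell_u*\ell_u*\rho$, with an extra factor $\log(1/u)$. Take $u=t^2/\tau$ and $x=y+\Sigma$ with $|y|\le2\tau$. By (\ref{sig}) and Jensen's inequality, the right-hand side of (\ref{shift}) has mean $O(\log L)$. Since also $\|\ell_u-\ell_t\|_1\le4\log L$, the first claim follows.

Under \textbf{(B)}, use a smooth cutoff to write $\ell_t$ as a sum of two functions. The first is supported in a small fixed interval and has mass $O(L)$. The second does not depend on $t$, is bounded, and has a bounded and integrable derivative. Together with (\ref{Mup}), this gives for $E\in J$ and all $x$
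\begin{equation}\label{hold}
|M_j(t,E+x)-M_j(t,E)|\le CL^j\min(|x|,1)^\alpha .
\end{equation}
We conclude again by (\ref{sig}) and Jensen's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{th1} and Corollary~\ref{cor}}

By (\ref{Mup}) and Lemmas~\ref{lem_22} and~\ref{lem_self}, $r^+\le(4\|\rho\|_\infty+o(1))tL$ uniformly in $E$. So if $4g\|\rho\|_\infty<1$ and $K$ is large, all energies are localized for $t\le g/(K\log K)$. This is the lower bound in Corollary~\ref{cor}. The upper bound follows from Theorem~\ref{th1} at a regular energy with $\rho(E)$ close to $\|\rho\|_\infty$.

Suppose that $\rho$ is continuous at $E$, and let $\epsilon>0$. At all energies in a fixed small neighborhood of $E$, the bound (\ref{sig}) and Lemma~\ref{lem_self} give $m_j^\pm=(\rho(E)+O(\epsilon)+o(1))(2L)^j$. Hence $r^\pm=(4\rho(E)+O(\epsilon)+o(1))tL$ there, and Proposition~\ref{prop1} gives the theorem.

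Now let $E$ be regular of the second kind. The mean of $|\rho(E+x)-\rho(E)|$ over $|x|\le3u$ tends to $0$ with $u$. We sum over the dyadic blocks $u\le|x|\le2u$, taking $|y|\le|x|$ by symmetry in the case of $M_2$. This gives
\[
M_j=(\rho(E)+o(1))(2L)^j,\qquad j=1,2 .
\]
If $\rho(E)=0$, then $r^+=o(tL)$ and we are done. Otherwise $E\in\cS_t$ and $r^-\ge(2\rho(E)+o(1))tL$, so $(t,E)$ is extended for $t\ge1/(\rho(E)K\log K)$. Only $t\asymp1/(K\log K)$ remains. There we take $\tau=Kt^2$ and use the following lemma, proved in the appendix.

\begin{mylemma}\label{lem_leb}
If $E$ is regular, $\rho(E)>0$ and $t\asymp1/(K\log K)$, then $w_\nu(y)\to\rho(E)$ as $K\to\infty$, uniformly in $|y|\le2Kt^2$ and $\nu\in\cA_{t,E}$.
\end{mylemma}

Lemmas~\ref{lem_22} and~\ref{lem_self} then give $r^\pm=(4\rho(E)+o(1))tL$, which completes the proof.

\subsection{Proof of Theorem~\ref{th2}}

For $E\in J$ and small $t$ we have
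\begin{equation}\label{Mlow}
M_j\ge c\,(1+M_0L^j),\qquad j=1,2 .
\end{equation}
Indeed, $M_j\ge(\ell_1^{*j}*\rho)(E)\ge c$, which suffices if $M_0\le t^{\alpha/2}$. If $M_0>t^{\alpha/2}$, then $\rho\ge M_0/2$ within distance $ct^{1/2}$ of $E$.

Write $\partial=t\,\dd/\dd t$. Since $\partial\ell_t$ is minus the sum of the unit masses at $\pm t$, the bound (\ref{hold}) gives $|\partial M_1|\le2M_0+Ct^\alpha$ and $|\partial M_2|\le CM_1$. With (\ref{Mlow}) we obtain
\begin{equation}\label{slow}
|\partial\log\Lambda|\le C/L .
\end{equation}
So $t\Lambda$ is increasing, and $t_*$ is well defined and at most $C/K$. We take $C_0$ large enough that $6t_*\le C_0/K$.

Lemmas~\ref{lem_22} and~\ref{lem_self} give
\begin{equation}\label{err}
|r^\pm/t-\Lambda|\le CL(t+s)^{\alpha/2}\quad\text{under \textbf{(B)}},\qquad
|r^\pm/t-\Lambda|\le CL(t+s)\quad\text{under \textbf{(C)}}.
\end{equation}
The first error is at most $K^{-\alpha/2+o(1)}$, while $\Lambda\ge c$. The theorem now follows from (\ref{slow}) and Proposition~\ref{prop1}.

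\subsection{Proof of Theorem~\ref{th4}}

The case $g<1/2$ is contained in Corollary~\ref{cor}. Let $\Delta=|1-|E||$, and define $a\in[0,1]$ by $t^a=\min(1,\max(\Delta,t))$. Direct integration gives
\[
M_1=(1-a/2)L+O(1)\quad(|E|\le1),\qquad M_1=aL/2+O(1)\quad(|E|\ge1).
\]
For $|E|\le1$ we compute $M_2=\int\ell_t(x)M_1(t,E+x)\,\dd x$. If $t<|x|<t^a/2$, then $M_1(t,E+x)=M_1(t,E)+O(1)$. If $2t^a<|x|<1/2$, then $M_1(t,E+x)+M_1(t,E-x)=L+O(1)$. The other values of $x$ contribute $O(L)$. Hence
\[
M_2=(2-2a+a^2)L^2+O(L).
\]
For $\Delta\le tL$, on either side of the jump, (\ref{shift}) and its analogue for $M_2$ give $M_1=L/2+o(L)$ and $M_2=L^2+o(L^2)$.

Let $t=g/(K\log K)$, so that $s\asymp t$. By (\ref{sig}), $m_0^\pm=\rho(E)+o(1)$ when $\Delta\ge tL$. In all cases $0\le m_0^\pm\le1/2$. Set $h(a)=1-a/2+\sqrt{1-a+a^2/2}$. Lemmas~\ref{lem_22} and~\ref{lem_self} give, uniformly in $E$,
\[
\begin{array}{ll}
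Kr^\pm=g\,h(a)+o(1)&\text{if }|E|\le1-tL,\\[1mm]
g/2-o(1)\le Kr^\pm\le g\,h(1)+o(1)\qquad&\text{if }\Delta\le tL,\\[1mm]
Kr^\pm=g\,a/2+o(1)&\text{if }|E|\ge1+tL .
\end{array}
\]
The function $h$ decreases strictly from $2$ to $1/(2\sqrt2-2)$, and $a(g)$ solves $g\,h(a)=1$. Also, $\cS_t$ reaches $\Delta=K^{-1/2+o(1)}$ outside the band. Proposition~\ref{prop1} now gives the three cases with $1/2<g\le4$.

Finally let $g>4$. For $g/(K\log K)\le t\le C_0/K$ and $E\in\cS_t$, we have $M_1\ge\frac14\log K-O(1)$. So $Kr^-\ge Kt\,(M_1-O(\log L))>1$. For $t\ge C_0/K$, Proposition~\ref{prop2} applies to all of $\cS_t$, because $|V-E|\le2+2t\sqrt K\le c_0Kt$. The two endpoints of the spectrum are almost surely not eigenvalues, by spectral averaging.

\section{Uniqueness of the critical hopping}\label{sec_unique}

We prove Theorem~\ref{th3}. By Theorem~\ref{th2}, only $t_*/2\le t\le2t_*$ has to be considered. We shall see that $\cA_{t,E}$ is then a single point. So $r^+=r^-=:r$, and $r$ is continuous in $(t,E)$ by compactness and Lemma~\ref{lem_r}. We shall also see that $r$ is strictly increasing in $t$. Define $t_c$ by $Kr=1$. It is continuous in $E$, it separates the two phases by Proposition~\ref{prop1}, and (\ref{tc}) follows from (\ref{slow}) and (\ref{err}).

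\subsection{Positive Lipschitz densities}

Assume \textbf{(C)}. We restrict $t$ to a window $[c/(K\log K),C/(K\log K)]$ that contains $[t_*/2,2t_*]$ for all $E\in J$. Fix $\delta\in(0,1)$ such that the assumptions hold within distance $10\delta$ of $J$. We say that a function has \emph{size} $A$ if it is a sum $\Theta_1+\Theta_2$ as follows. The function $\Theta_1$ is supported in $[-2\delta,2\delta]$ and $\|\Theta_1\|_1\le A$. The function $\Theta_2$ is bounded by $A$ and $A$-Lipschitz. The next lemma is proved in the appendix.

\begin{mylemma}\label{lem_lip}
For $K$ large, $\cA_{t,E}$ is a single point. The associated density $w$ is $C$-Lipschitz on $[-4\delta,4\delta]$. If $\pm\rho'\ge c$ near $J$, then $\pm w'\ge c/2$ on that interval. Let $\bar w$ be the density associated with $(\bar t,\bar E)=(e^\epsilon t,E)$ or $(t,E+\epsilon)$, where $\epsilon>0$ is small. Then, for every $\Theta$ of size $A$,
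\[
\Big|\int\big(\bar w(u)-w(u+\bar E-E)\big)\Theta(u)\,\dd u\Big|\le Cs\epsilon A .
\]
\end{mylemma}

Let $f\ge0$ be an eigenfunction of $T$ for the eigenvalue $r$, and let $\psi=Uf$. Since $rf=C_w\psi$ with $w,\psi\in L^2$, the function $f$ is bounded and continuous. We have $m_j^\pm=(\rho(E)+o(1))(2L)^j$ and $r=(4\rho(E)+o(1))tL$. The inequality (\ref{mat}) and its reverse then show that $a^-(f)\asymp a^+(f)\asymp b(f)/L$. Normalize $b(f)=L$. Then $f\ge c$ on $[-t,t]$, and $f\le C$ everywhere by (\ref{split}).

Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is $\psi$ times a smooth cutoff that equals $1$ on $[-\delta/2,\delta/2]$ and is supported in $[-\delta,\delta]$. Then $tL\le\|\psi_1\|_1\le CtL$. Let $\omega$ be the modulus of continuity of $f$ on $[-\delta,\delta]$. For small $h$ we have $|\psi_2(x+h)-\psi_2(x)|\le Ct(h+\omega(h))$. So the equation $rf=C_w\psi$ gives
\[
r\,\omega(h)\le CtLh+Ct\,(h+\omega(h)).
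\]
Hence $f$ is $C$-Lipschitz on $[-\delta,\delta]$. It follows that $|\psi_2(x)|\le Ct/(1+|x|)$ and $|\psi_2'(x)|\le Ct/(1+x^2)$.

Use bars for the same objects at $(\bar t,\bar E)$. By the bounds above,
\[
\psi*\bar\psi=\psi_1*\bar\psi_1+\Theta_2 ,
\]
where $\Theta_2$ and its derivative are $O(t^2L)$. In particular $\psi*\bar\psi$ has size $Ct^2L^2$. Let $B(u)=\int f(x)\bar f(u^2/x)\,\dd x/|x|$. Subtracting $\langle\bar\psi,C_w\psi\rangle=r\bar tB(\bar t)$ from $\langle\psi,C_{\bar w}\bar\psi\rangle=\bar rtB(t)$ gives
\begin{equation}\label{ident}
\bar r\,t\,B(t)-r\,\bar t\,B(\bar t)=\int(\bar w-w)\,(\psi*\bar\psi).
\end{equation}
The region $|x|>t$ alone gives $B(t)\ge cL$, so $r\,tB(t)\ge ct^2L^2$.

Take first $(\bar t,\bar E)=(e^\epsilon t,E)$. We have
\[
B(u)=\int_{|x|>t}f(x)\bar f\Big(\frac{u^2}x\Big)\frac{\dd x}{|x|}+\int_{|z|>u^2/t}f\Big(\frac{u^2}z\Big)\bar f(z)\frac{\dd z}{|z|}.
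\]
As $f$ and $\bar f$ are bounded, and Lipschitz near $0$, this shows that $|B(\bar t)-B(t)|\le C\epsilon$. By Lemma~\ref{lem_lip}, the right-hand side of (\ref{ident}) is $O(s\epsilon t^2L^2)$. Therefore
\[
\bar r/r=e^\epsilon\,(1+O(\epsilon/L))>1 .
\]

Take now $(\bar t,\bar E)=(t,E+\epsilon)$, and suppose that $\rho'\ge c$ near $J$. By Lemma~\ref{lem_lip}, the right-hand side of (\ref{ident}) is at least
\[
\tfrac c2\,\epsilon\,\|\psi_1\|_1\|\bar\psi_1\|_1-C\epsilon t^2L-Cs\epsilon t^2L^2>0 .
\]
So $r$ increases strictly with $E$, and $t_c$ decreases strictly. The case $\rho'\le-c$ is symmetric.

\subsection{Smooth densities}

Assume \textbf{(D)}, and let $t_*/6\le t\le6t_*$. When $\rho(E)$ is small, the matrix in (\ref{mat}) is close to a Jordan block and the previous argument fails. We use instead that its discriminant stays nonnegative under perturbation, because $r$ is real. The following lemma is proved in the appendix. Recall that $\partial=t\,\dd/\dd t$.

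\begin{mylemma}\label{lem_smooth}
For $K$ large, $\cA_{t,E}$ is a single point. For every $m$, the associated density $w$ is a $C^2$ function of $t$ with values in the Sobolev space $W^{m,1}$, and $\|\partial^j(w-\rho(E+\cdot))\|_{W^{m,1}}\le C_ms$ for $j=0,1,2$.
\end{mylemma}

Let $\chi\geq0$ be smooth and even, with $\chi=0$ on $[-\frac12,\frac12]$ and $\chi(u)+\chi(1/u)=1$. Set $\ell(x)=\chi(x/t)/|x|$. Then (\ref{split}) holds with this $\ell$ and without its third integral. On the Sobolev space $W^{4,2}$, write $T/t=\mathsf A\mathsf B+\mathsf R$, where
\[
\mathsf Bf=\Big(f(0),\int\ell f\Big),\qquad \mathsf A(a,b)=a\,\ell*w+b\,w,
\]
\[
\mathsf Rf(y)=\int\ell(x)w(y+x)\big[f(t^2/x)-f(0)\big]\dd x+\int\ell(z)f(z)\big[w(y+t^2/z)-w(y)\big]\dd z .
\]
These operators are $C^2$ in $t$. The two brackets and their $\partial$-derivatives are $O(t^2/|x|)$ and $O(t^2/|z|)$, the second one in the $W^{4,2}$ norm. Hence, for $j\le2$,
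\[
\|\partial^j\mathsf R\|\le Ct,\qquad \|\partial^j\mathsf A\|+\|\partial^j\mathsf B\|\le CL .
\]

The matrix $\mathsf B\mathsf A$ is that of (\ref{mat}), with entries $m_j=(\ell^{*j}*w)(0)$. The functions $\partial\ell$ and $\partial^2\ell$ are supported in $[-2t,2t]$ and bounded in $L^1$, and their integrals are $-2$ and $0$. Also $\int(\ell-\ell_t)=0$. Call a quantity \emph{negligible} if it is $O(K^{-1/2})$. Lemma~\ref{lem_smooth} shows that, up to negligible errors,
\[
m_1=M_1,\qquad\partial m_1=-2\rho(E),\qquad\partial^2m_1=0,\qquad\partial^2(m_0m_2)=8\rho(E)^2 .
\]

A number $\lambda=m_1+x\in[m_1/2,CL]$ is an eigenvalue of $T/t$ on $W^{4,2}$ if and only if
\[
F(x,t):=\det\big(\lambda-\mathsf B(1-\mathsf R/\lambda)^{-1}\mathsf A\big)=0 .
\]
We have $F=x^2-m_0m_2+O(tL^4)$. The same error bound holds after up to two derivatives $\partial$ and any fixed number of derivatives in $x$. The eigenfunction of Lemma~\ref{lem_r} lies in $W^{4,2}$, since $w\in W^{4,1}$. By (\ref{err}), $r/t$ lies in the range of $\lambda$ considered. So $r/t-m_1$ is the largest zero of $F(\cdot,t)$.

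The function $F$ is strictly convex in $x$. Its minimum is attained at a point $x_0$, and both $x_0$ and $\partial x_0$ are negligible. Let $\mathcal M=-F(x_0,t)$. Then $\mathcal M\ge0$, because $F$ has a real zero. Moreover $\partial^2\mathcal M=8\rho(E)^2+o(1)$. By Taylor's formula, $F=(x-x_0)^2q-\mathcal M$, where $q-1$ and its first derivatives are negligible. The largest zero thus solves $(x-x_0)\sqrt q=\sqrt{\mathcal M}$.

We now use Glaeser's argument \cite{Gl}. Let $t_*/2\le t\le2t_*$, and choose $\beta=3\rho(E)+o(1)>0$ with $\partial^2\mathcal M\le\beta^2$. Since $\mathcal M\ge0$, Taylor's formula in $\log t$ gives $|\partial\mathcal M|\le\mathcal M/h+h\beta^2/2$ for $0<h\le1$. Taking $h=\min(1,\sqrt{\mathcal M}/\beta)$ shows that $\sqrt{\mathcal M}$ is Lipschitz, with $|\partial\sqrt{\mathcal M}|\le\frac12\sqrt{\mathcal M}+\beta$. So $r$ is Lipschitz, and almost everywhere
\[
|\partial(r/t)|\le\big(\tfrac12+o(1)\big)\sqrt{\mathcal M}+5\rho(E)+o(1).
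\]
On the other hand, $r/t=M_1+\sqrt{\mathcal M}+o(1)$, and $M_1\ge c(1+\rho(E)L)$ by (\ref{Mlow}). Hence $|\partial(r/t)|<r/t$, and $r$ is strictly increasing in $t$. This completes the proof of Theorem~\ref{th3}.

\section{Explicit formulas and numerical comparison}\label{sec_num}

Assume \textbf{(C)} and write $\rho_0=\rho(E)$. For $j=0,1$, define
\[
I_j=\int\frac{\rho(E+x)-\rho_0\mathbf 1(|x|<1)}{|x|}\,(\log|x|)^j\,\dd x .
\]
An elementary integration gives
\[
\ell_t*\ell_t(x)=\frac2{|x|}\Big[\log\Big(\frac{|x|}t+1\Big)+\mathbf 1(|x|>2t)\log\Big(\frac{|x|}t-1\Big)\Big].
\]
The integral of this function over $[-1,1]$ is $4L^2+\pi^2/3+O(t)$. For $|x|>2t$ it equals $4(L+\log|x|)/|x|+O(t^2/|x|^3)$. Up to $O(t)$, we thus have $M_1=2\rho_0L+I_0$ and $M_2=\rho_0(4L^2+\pi^2/3)+4LI_0+4I_1$. So the critical hopping is given, with the relative error in (\ref{tc}), by
\begin{equation}\label{explicit}
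Kt\left(X+\sqrt{X^2+\tfrac{\pi^2}3\rho_0^2+4\rho_0I_1-I_0^2}\,\right)=1,\qquad X=2\rho_0\log\frac1t+I_0 .
\end{equation}
This can be expanded to any order in $1/\log K$. The first terms, which confirm the form of the correction anticipated in \cite{Bapst}, are
\[
\frac1{Kt_c}=4\rho_0\big(\log K+\log\log K+\log(4\rho_0)\big)+2I_0+o(1).
\]

At $E=0$, the uniform distribution on $[-1,1]$ has $I_0=I_1=0$. The standard Cauchy distribution has $I_0=0$ and $I_1=\pi/12$. Equation (\ref{explicit}) becomes, respectively,
\begin{equation}\label{two}
Kt\Big(L+\sqrt{L^2+\pi^2/12}\Big)=1,\qquad \frac{2Kt}\pi\Big(L+\sqrt{L^2+\pi^2/6}\Big)=1 .
\end{equation}
The leading term $4\rho_0L$ is thus multiplied by $1+\pi^2/(48L^2)+\cdots$ in the first case, and by $1+\pi^2/(24L^2)+\cdots$ in the second. The factor $1+\pi^2/(24L^2)$ is proposed in \cite{Bapst} for both. It is correct for the Cauchy distribution, and its correction term must be halved for the uniform one.

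Table~\ref{tab} compares (\ref{two}) with the numerical values of \cite{Bapst}. Our theorems do not cover such small $K$, but the agreement is already good.

\begin{table}[h]
\begin{tabular}{|c||c|c||c|c|}
\hline
$K$ & uniform, Eq.~(\ref{two}) & uniform, numerical & Cauchy, Eq.~(\ref{two}) & Cauchy, numerical\\ \hline
2 & 0.150 & 0.153 & 0.318 & 0.334\\
3 & 0.187 & 0.188 & 0.363 & 0.372\\
4 & 0.207 & 0.208 & 0.388 & 0.394\\
6 & 0.230 & 0.231 & 0.418 & 0.421\\
12 & 0.260 & 0.261 & 0.456 & 0.457\\
\hline
\end{tabular}
\caption{Critical values of $tK\log K$ at $E=0$. The numerical values are those labeled $g_c^{\mathbf{(B)}}$ in \cite{Bapst}. The limits as $K\to\infty$ are $1/2$ and $\pi/4$.}
\label{tab}
\end{table}

\section{Conclusion}\label{sec_ccl}

The leading-order prediction of Abou-Chacra, Anderson and Thouless holds for every bounded density, with purely absolutely continuous spectrum for all larger hoppings. For H\"older densities, the single equation (\ref{closed}) locates the transition up to a power of $K$. If $\rho$ is smooth and compactly supported, Theorem~\ref{th3} and Proposition~\ref{prop2} determine the phase at every point of the $(t,E)$ plane, apart from one continuous curve and the edges of the spectrum.

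Several questions remain. We have not proved that the transition is unique at a jump of $\rho$, or at a zero of a density that is not smooth. In particular, Theorem~\ref{th4} confines the transition to a small window, but does not show that this window contains a single mobility edge. For unbounded potentials our estimates are not uniform as $|E|\to\infty$. Finally, we say nothing about the critical point itself, or about potentials without a bounded density.

\appendix
\section{Estimates on the real recursion}

\subsubsection{Proof of Lemma~\ref{lem_leb}}

At a point of continuity the lemma follows from (\ref{sig}), so let $E$ be regular of the second kind. Put $\sigma=Kt^2$. Since $\cR\cA_{t,E}=\cA_{t,E}$, we have $w_\nu(y)=\E\rho(E+y+\sigma Z)$, where
\[
Z=\sum_{i=1}^{K-1}\frac1{KD_i}.
\]
The $D_i$ are independent copies of $D=V-E-\Sigma$, with $\Sigma$ as in (\ref{sig}). Note that $Ks\to0$. Fix a large $A$.

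We first show that $Z$ is tight. With probability at least $1-2\|\rho\|_\infty/A$, all the $|D_i|$ exceed $u=1/(AK)$. The truncated sum $\sum_i(KD_i)^{-1}\mathbf 1(|D_i|>u)$ has variance at most $2\|\rho\|_\infty A$. Its mean is $(K-1)/K$ times
\[
\E\int_{|x|>u}\rho(E+\Sigma+x)\,\frac{\dd x}x .
\]
By (\ref{shift}), (\ref{sig}) and Jensen's inequality, this differs from $\int_{|x|>u}\rho(E+x)\,\dd x/x$ by at most $C\log(2+CAKs)$. It is therefore bounded, and $Z$ is tight.

Next, $\P(|\Sigma|>1/K)\le CKs\to0$. As $E$ is a Lebesgue point, for $K$ large
\[
\P(1\le K|D|\le A)\ge\rho(E)(A-3)/K .
\]
So, with probability at least $1-e^{-\rho(E)(A-3)/2}$, some $i$ satisfies $1\le K|D_i|\le A$. Restricted to this event for a given $i$, the variable $1/(KD_i)$ has density at most $\|\rho\|_\infty A^2/K$. The same then holds for $Z$. Summing over $i$, the density of $Z$ on the union of these events is at most $\|\rho\|_\infty A^2$.

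Hence, for each $\epsilon>0$, there is $A'$ such that outside an event of probability $\epsilon$ both $|Z|$ and the density of $Z$ are at most $A'$. For $|y|\le2\sigma$ this gives
\[
|w_\nu(y)-\rho(E)|\le\epsilon\|\rho\|_\infty+A'\int_{|x|\le A'+2}|\rho(E+\sigma x)-\rho(E)|\,\dd x ,
\]
and the last integral tends to $0$.

\subsubsection{Proof of Lemma~\ref{lem_lip}}

A uniqueness result of this kind is proved in \cite{AL} under global assumptions on $\rho$. Let $\mathcal F$ be the set of functions $F(u)=\E\rho(E+u+\Sigma)$, where $E\in J$ and $\Sigma$ is a sum of at most $K$ independent variables $y_i$. Each $y_i$ is required to have its law in some $\cA_{t_i,E_i}$, with $t_i$ in the window and $E_i\in J$. The density of $y_i$ is then $p_i(y)=t_i^2y^{-2}F_i(t_i^2/y)$ with $F_i\in\mathcal F$.

\emph{Regularity.} Let $\omega(h)\le\|\rho\|_\infty$ be the largest modulus of continuity on $[-4\delta,4\delta]$ of a function in $\mathcal F$. Take $0<h\le\delta/(4K)$. Write $\rho(E+\cdot)=\rho_1+\rho_2$, where $\rho_1$ is bounded and Lipschitz and $\rho_2$ vanishes on $[-9\delta,9\delta]$. Let $\chi$ be a smooth cutoff that equals $0$ on $|y|\le\delta/K$ and $1$ on $|y|\ge2\delta/K$, with $|\chi'|\le CK$.

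If $|u|\le4\delta$ and $\rho_2(u+\Sigma)\ne0$, then $\chi(y_j)=1$ for some $j$. So, with $\Sigma_j=\Sigma-y_j$,
\[
F_2(u):=\E\rho_2(u+\Sigma)=\sum_j\E\Big[\prod_{i<j}(1-\chi(y_i))\int\rho_2(u+\Sigma_j+y)\,(\chi p_j)(y)\,\dd y\Big].
\]
The difference $(\chi p_j)(y-h)-(\chi p_j)(y)$ vanishes for $|y|<\delta/(2K)$. Elsewhere, since $K^2t^2\to0$, its modulus is at most $Ct^2(|y|^{-3}h+y^{-2}\omega(h))$. The integral of this bound is at most $CK^2t^2(h+\omega(h))$. Its integral over $|y|\ge\delta$ is at most $Ct^2(h+\omega(h))$.

Only $|y|\ge\delta$ contributes when $|\Sigma_j|\le4\delta$, and $\P(|\Sigma_j|>4\delta)\le Cs$. Therefore
\[
|F_2(u+h)-F_2(u)|\le C(Kt^2+sK^3t^2)\,(h+\omega(h))=o(1)\,(h+\omega(h)).
\]
It follows that $\omega(h)\le Ch$, and that the Lipschitz constant of $F_2$ is $o(1)$. Since $\P(|\Sigma|>4\delta)=o(1)$, we also see that $\pm\rho'\ge c$ implies $\pm F'\ge c/2$ on $[-4\delta,4\delta]$.

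\emph{Contraction.} Let $\|\Phi\|_*$ be the sum of $\sup|\Phi|$ and the Lipschitz constant of $\Phi$ on $[-\delta,\delta]$. Set
\[
\|\nu-\nu'\|^*=\sup_{\|\Phi\|_*\le1}\Big|\int\Phi\,\dd(\nu-\nu')\Big|\le2 .
\]
If $F\in\mathcal F$ and $\Theta$ has size $A$, the previous step shows that
\begin{equation}\label{test}
\Big\|\int F(\cdot+u)\Theta(u)\,\dd u\Big\|_*\le CA .
\end{equation}
Let $\nu$ and $\nu'$ belong to sets $\cA$ as above. Replacing the summands one at a time and using (\ref{test}), we get at any common energy in $J$
\begin{equation}\label{tele}
\Big|\int(w_\nu-w_{\nu'})\Theta\Big|+\Big|\int(\widetilde w_\nu-\widetilde w_{\nu'})\Theta\Big|\le CKA\,\|\nu-\nu'\|^* .
\end{equation}
If $\|\Phi\|_*\le1$, then $\Theta(u)=\Phi(t^2/u)-\Phi(0)$ has size $Ct^2L$, and $\int\Phi\,\dd\cR\nu=\Phi(0)+\int\widetilde w_\nu\Theta$. Thus $\|\cR\nu-\cR\nu'\|^*\le Cs\|\nu-\nu'\|^*$. Since $\cR\cA_{t,E}=\cA_{t,E}$ and $s\to0$, the set $\cA_{t,E}$ has diameter zero.

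\emph{Dependence on the parameters.} Changing $E$ by $\epsilon$ translates $\widetilde w_\nu$. By (\ref{test}), this changes $\cR\nu$ by $O(\epsilon t^2L)$ in the norm $\|\cdot\|^*$.

Changing $t$ to $\bar t=e^\epsilon t$ changes $\int\Phi\,\dd\cR\nu$ by
\[
\int\widetilde w_\nu(u)\big[\Phi(\bar t^2/u)-\Phi(t^2/u)\big]\dd u .
\]
For $|u|\ge\bar t^2/\delta$ the bracket is $O(\epsilon t^2/|u|)$, which contributes $O(\epsilon t^2L)$. For $|u|<\bar t^2/\delta$, substitute $u\to e^{2\epsilon}u$ in the first term. As $\widetilde w_\nu$ is bounded and Lipschitz near $0$, this part is $O(\epsilon t^2)$.

In both cases the two fixed points satisfy $\|\nu-\bar\nu\|^*\le Cs\|\nu-\bar\nu\|^*+C\epsilon t^2L$. So $\|\nu-\bar\nu\|^*\le C\epsilon t^2L$, and (\ref{tele}) at the energy $\bar E$ completes the proof.

\subsubsection{Proof of Lemma~\ref{lem_smooth}}

Write $\|\cdot\|_{(m)}$ for the $W^{m,1}$ norm, and $\rho_E=\rho(E+\cdot)$. For $p\in W^{4,1}$, define the convolution operator
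\[
\mathcal N_t(p)F(y)=\int p(u)\,\big[F(y+t^2/u)-F(y)\big]\,\dd u .
\]
If $\nu$ is the law of $t^2/D$ and $D$ has density $p$, then $\widetilde w_\nu=(1+\mathcal N_t(p))^K\rho_E$ and $w_\nu=(1+\mathcal N_t(p))^{K-1}\rho_E$. If $\int p=1$, the norm of $1+\mathcal N_t(p)$ on each $W^{m,1}$ is at most $\|p\|_1$. We claim that
\begin{equation}\label{Nt}
\|\partial^j\mathcal N_t(p)F\|_{(m)}\le C_m\,t^2L\,\|p\|_{(4)}\|F\|_{(m+3)},\qquad j=0,\dots,3 .
\end{equation}
To see this, split the integral with a smooth cutoff at $|u|\asymp t^2$. In the outer part, the bracket and its $\partial$-derivatives have norm $O(t^2/|u|)$. In the inner part, substitute $u=t^2v$. The derivatives then fall on $t^2p(t^2v)$, and are $O(t^2)$.

Consider the map $(t,p)\mapsto(1+\mathcal N_t(p))^K\rho_E$ on the set where $\int p=1$, $\|p\|_1<1+1/K$ and $\|p\|_{(4)}<2\|\rho\|_{(4)}$. By (\ref{Nt}) it is $C^2$ with values in each $W^{m,1}$. Its derivatives of order one and two in $(\log t,p)$ are $O(s)$.

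In particular, for fixed $t$ it is a contraction of the closed convex set of probability densities with $\|p\|_{(4)}\le\|\rho\|_{(4)}$. This set contains every $\widetilde w_\nu$, so $\cA_{t,E}$ is a single point. The fixed point $p$ depends continuously on $t$. By the implicit function theorem it is $C^2$ in $t$, with $\partial p$ and $\partial^2p$ of order $s$. Inserting it into $w=(1+\mathcal N_t(p))^{K-1}\rho_E$ and using (\ref{Nt}) once more proves the lemma.

\begin{thebibliography}{99}
\bibitem{And} P.~W. Anderson, Phys. Rev. \textbf{109}, 1492 (1958).
\bibitem{AWbook} M. Aizenman and S. Warzel, \emph{Random Operators}, Graduate Studies in Mathematics \textbf{168} (AMS, 2015).
\bibitem{ACAT} R. Abou-Chacra, P.~W. Anderson and D.~J. Thouless, J. Phys. C \textbf{6}, 1734 (1973).
\bibitem{ACT} R. Abou-Chacra and D.~J. Thouless, J. Phys. C \textbf{7}, 65 (1974).
\bibitem{AM} M. Aizenman and S. Molchanov, Commun. Math. Phys. \textbf{157}, 245 (1993).
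\bibitem{Ai} M. Aizenman, Rev. Math. Phys. \textbf{6}, 1163 (1994).
\bibitem{Kl} A. Klein, Adv. Math. \textbf{133}, 163 (1998).
\bibitem{AW} M. Aizenman and S. Warzel, J. Eur. Math. Soc. \textbf{15}, 1167 (2013).
\bibitem{AW11} M. Aizenman and S. Warzel, EPL \textbf{96}, 37004 (2011).
\bibitem{Bapst} V. Bapst, \emph{The large connectivity limit of the Anderson model on tree graphs}, J. Math. Phys. \textbf{55}, 092101 (2014), arXiv:1303.4908.
\bibitem{AL} A. Aggarwal and P. Lopatto, \emph{Mobility edge for the Anderson model on the Bethe lattice}, arXiv:2503.08949.
\bibitem{LL} S. Liu and P. Lopatto, \emph{Mobility edge for the Anderson model on random regular graphs}, arXiv:2603.14230.
\bibitem{Par} G. Parisi, S. Pascazio, F. Pietracaprina, V. Ros and A. Scardicchio, J. Phys. A \textbf{53}, 014003 (2020), arXiv:1812.03531.
\bibitem{TCT} L. Tonetti, L.~F. Cugliandolo and M. Tarzia, \emph{Anderson localization and the localization landscape on the Bethe lattice: exact results and limits of the landscape picture}, arXiv:2605.29745.
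\bibitem{KS} H. Kunz and B. Souillard, Commun. Math. Phys. \textbf{78}, 201 (1980); J. Physique Lett. \textbf{44}, L411 (1983).
\bibitem{New} J.~D. Newburgh, Duke Math. J. \textbf{18}, 165 (1951).
\bibitem{KR} M.~G. Krein and M.~A. Rutman, Uspekhi Mat. Nauk \textbf{3}, no.~1, 3 (1948).
\bibitem{BCS} E. Bordiga, G. Cipolloni and M. Salvi, \emph{Sharp threshold for the emergence of absolutely continuous spectrum in Galton--Watson trees}, arXiv:2612.26946.
\bibitem{SW} B. Simon and T. Wolff, Commun. Pure Appl. Math. \textbf{39}, 75 (1986).
\bibitem{Gl} G. Glaeser, Ann. Inst. Fourier \textbf{13}, no.~2, 203 (1963).
\end{thebibliography}

\end{document}
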